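\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{On the bass note spectrum of hyperbolic orbifolds and the conjecture of Kravchuk, Maz\'a\v{c} and Pal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
Let $X$ be a closed, connected, orientable hyperbolic $2$-orbifold, and let $\lambda_1(X)$ be the smallest positive eigenvalue of its Laplacian. We determine the set of all values taken by $\lambda_1(X)$. It consists of the interval $(0,\lambda_1(2,3,9)]$ together with the first eigenvalues of the triangle orbifolds $(2,3,8)$, $(2,4,5)$ and $(2,3,7)$. This proves a conjecture of Kravchuk, Maz\'a\v{c} and Pal \cite{KMP24}, whose bootstrap bounds come close to the endpoint of the interval without reaching it. The main step is a sharp inequality on the moduli space of orbifolds of signature $(2,2,2,3)$: we show that $\lambda_1$ is maximized there by the regular threefold cover of the $(2,3,9)$ orbifold, and by no other point. The proof compares orbifolds which differ by a Fenchel--Nielsen twist, and it requires no machine computation.
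\end{abstract}

\maketitle

\section{Introduction}

\subsection{The first eigenvalue of a surface}
The problem of making the first eigenvalue of a closed surface as large as possible goes back to Hersch \cite{He70}, who proved that the round sphere is optimal among spheres of a given area. Yang and Yau \cite{YY80} extended his upper bound to every genus. One can also fix the curvature and vary only the conformal structure. For flat tori of a given area the spectrum is explicit, and the hexagonal torus is optimal.

In curvature $-1$ the problem is of a different nature. The expected maximizers are again the most symmetric surfaces, but no formula for their eigenvalues is known. A sharp inequality must therefore be proved without knowing the constant which appears in it.

\subsection{The bass note spectrum and the conjecture of Kravchuk, Maz\'a\v{c} and Pal}
By an \emph{orbifold} we always mean a quotient $X=\Gamma\backslash\HH$ of the hyperbolic plane by a cocompact discrete subgroup of $\mathrm{PSL}(2,\mathbb{R})$. In the terminology of Sarnak \cite{Sa23}, the set
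\[
\cB=\{\lambda_1(X):\ X \text{ is an orbifold}\}
\]
is the \emph{bass note spectrum} of this family. Let $\lambda_1(p_1,p_2,p_3)$ denote the first eigenvalue of the sphere with three cone points of orders $p_1,p_2,p_3$. On the basis of numerical experiments, Kravchuk, Maz\'a\v{c} and Pal conjectured in \cite[Conjecture 4.2]{KMP24} that
\begin{equation}\label{eq:conj}
\cB=\big(0,\lambda_1(2,3,9)\big]\cup\big\{\lambda_1(2,3,8),\ \lambda_1(2,4,5),\ \lambda_1(2,3,7)\big\};
\end{equation}
see also \cite[Conjecture 6.1]{Ad25}. The four eigenvalues in \eqref{eq:conj} are approximately $15.79$, $23.08$, $28.08$ and $44.89$. We make no use of these approximations.

Triangle orbifolds are rigid, so the upper part of the interval must come from orbifolds which can be deformed. These turn out to be the spheres with cone points of orders $2,2,2,3$, whose moduli space has real dimension two. Thus \eqref{eq:conj} contains a sharp eigenvalue inequality on that moduli space.

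\subsection{The aim of this article}
We prove \eqref{eq:conj}. The argument has three steps.

First, we study twisting. An orbifold of signature $(2,2,2,3)$ can be cut along a geodesic arc joining two cone points of order two and then glued back with a twist. We show that, in the range of lengths and eigenvalues where a maximum of $\lambda_1$ can occur, the half twist gives a strictly larger $\lambda_1$ than every other twist; see Proposition \ref{prop:twist}.

Second, we apply this comparison to two different arcs on a maximizer. Each arc produces a reflection, and the product of the two reflections has order three. It follows that the unique maximizer is the regular threefold cover $X_*$ of the $(2,3,9)$ orbifold; see Theorem \ref{thm:max}.

Finally, we treat all other signatures. We find that exactly six orbifolds satisfy $\lambda_1(X)\geq\lambda_1(2,3,9)$, and \eqref{eq:conj} follows; see Theorem \ref{thm:main}.

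\subsection{Comparison with earlier results}
The best previous bounds come from the conformal bootstrap, as developed for hyperbolic surfaces in \cite{KMP24} and by Bonifacio \cite{Bo22}. In \cite[Theorem 4.3]{KMP24}, Kravchuk, Maz\'a\v{c} and Pal proved a large part of their conjecture by restricting the signatures for which $\lambda_1\geq15.7$ is possible. For the signature $(2,2,2,3)$, their computer-assisted bound is $\lambda_1\leq15.79144$, which is slightly above the numerical value of $\lambda_1(2,3,9)$. Radcliffe \cite{Ra24} has shown, under assumptions on the behavior of the numerics, that bootstrap bounds of this kind are not attained by orbifolds. From \cite{KMP24} we need only the closed form bound \eqref{eq:KMP} below, whose proof uses no computer.

Some of our auxiliary arguments have classical models. Lemma \ref{lem:triangle} is a hyperbolic counterpart of an inequality of Laugesen and Siudeja \cite{LS10} for Euclidean triangles. Lemma \ref{lem:pentagon} uses the conformal transplantation of P\'olya and Szeg\H{o} \cite{PS51}. In Section \ref{sec:twist} we derive relations among Fourier coefficients from automorphy, which is the principle behind Hejhal's algorithm \cite{Hej99}.

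\subsection{Outline}
Section \ref{sec:prelim} fixes notation, recalls the known inequalities that we use, and describes the orbifolds of signature $(2,2,2,n)$. The twist comparison occupies Section \ref{sec:twist}. The maximizer in signature $(2,2,2,3)$ is identified in Section \ref{sec:max}, and \eqref{eq:conj} is proved in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
The Laplacian $\Delta$ is taken to be non-negative, and eigenfunctions are real. We identify functions on $X$ with $\Gamma$-invariant functions on $\HH$. The number $\lambda_1(X)$ is the minimum of $\int|\nabla f|^2/\int f^2$ over non-zero $f\in H^1(X)$ of mean zero. It does not increase on passing to a finite cover.

An orbifold has \emph{signature} $(p_1,\ldots,p_k)$ if it has genus zero and cone points of orders $p_1,\ldots,p_k$. Its area is then $2\pi\big(k-2-\sum 1/p_i\big)$. We write $j_0=2.4048\ldots$ and $j_1=3.8317\ldots$ for the first positive zeros of the Bessel functions $J_0$ and $J_1$, and we set
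\[
\lambda_*=\lambda_1(2,3,9).
\]
The expansion $\sinh^{-2}r=\sum_{n\in\mathbb{Z}}(r+i\pi n)^{-2}$ gives, for $r>0$,
\begin{equation}\label{eq:sinh}
\frac1{r^2}-\frac13\leq\frac1{\sinh^2r}\leq\frac1{r^2}-\frac13+\frac{r^2}{15}.
\end{equation}

\subsection{Three known inequalities}
Suppose that $\Gamma$ admits a non-zero holomorphic modular form of weight $2\ell>0$. It is proved in \cite[Section 2]{KMP24} that $\lambda_1(X)$ is at most the larger root of $\lambda^2-(9\ell+1)\lambda+12\ell^2$, that is,
\begin{equation}\label{eq:KMP}
\lambda_1(X)\leq\tfrac12\Big(9\ell+1+\sqrt{33\ell^2+18\ell+1}\Big).
\end{equation}
By the Riemann--Roch theorem, one can take $\ell=1$ in positive genus, $\ell=2$ in signature $(2,2,2,3)$, and $\ell=3$ in signature $(3,3,4)$. In these three cases we get, respectively,
\begin{equation}\label{eq:KMP3}
\lambda_1(X)<9,\qquad \lambda_1(X)\leq16,\qquad \lambda_1(X)<23.4.
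\end{equation}

If $X$ has genus zero, then Hersch's inequality \cite{He70}, whose proof is unaffected by cone points, states that
\begin{equation}\label{eq:Hersch}
\lambda_1(X)\area(X)\leq8\pi.
\end{equation}

Lastly, let $\lambda^D(\Omega)$ be the lowest Dirichlet eigenvalue of a polygon $\Omega\subset\HH$ of area $2\pi(\cosh R-1)$. The Faber--Krahn inequality and Cheng's comparison theorem give $\lambda^D(\Omega)\geq j_0^2/R^2$; see \cite[Chapters III and IV]{Ch84}. In particular,
\begin{equation}\label{eq:FK}
\lambda^D(\Omega)>17\ \text{ if }\area(\Omega)\leq\frac\pi3,
\qquad
\lambda^D(\Omega)>23.5\ \text{ if }\area(\Omega)\leq\frac\pi4.
\end{equation}

\subsection{Radial eigenfunctions}
In polar coordinates $(r,\vartheta)$ on $\HH$, let $U_\lambda(r)$ be the radial solution of $\Delta U=\lambda U$ with $U_\lambda(0)=1$. Let $\mu(R)$ be the least $\lambda>0$ such that $U_\lambda'(R)=0$. The function $y=\sqrt{\sinh r}\,U_\lambda'$ satisfies
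\[
-y''+\Big(\frac14+\frac3{4\sinh^2r}\Big)y=\lambda y,
\]
and $\mu(R)$ is the lowest Dirichlet eigenvalue of this operator on $(0,R)$. It is also the lowest Dirichlet eigenvalue of a half disc of radius $R$, with eigenfunction $U_{\mu(R)}'(r)\sin\vartheta$. Thus $\mu$ is strictly decreasing. By \eqref{eq:sinh} the potential is at least $3/(4r^2)$, so
\begin{equation}\label{eq:mu}
\mu(R)\geq j_1^2/R^2.
\end{equation}

\begin{lemma}\label{lem:disc}
If $X$ contains an embedded copy of the quotient of an open disc of radius $R$ by a finite group of rotations, then $\lambda_1(X)\leq\mu(R)$.
\end{lemma}

\begin{proof}
Let $B$ be this copy. Let $f=U_{\mu(R)}$ on $B$, extended continuously by a constant. Then $\int_Bf=0$, so for every constant $c$ we have
$\int_X|\nabla f|^2=\mu(R)\int_Bf^2\leq\mu(R)\int_X(f-c)^2$.
\end{proof}

\subsection{Triangle orbifolds}
The orbifold of signature $(p_1,p_2,p_3)$ is the double of the triangle $\mathcal T$ with angles $\pi/p_1,\pi/p_2,\pi/p_3$. Its spectrum is the union of the Neumann and Dirichlet spectra of $\mathcal T$.

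\begin{lemma}\label{lem:triangle}
If the longest side of $\mathcal T$ has length $R$, then $\lambda_1(p_1,p_2,p_3)\geq\mu(R)$.
\end{lemma}

\begin{proof}
The triangle lies in a half disc of radius $R$, so its Dirichlet eigenvalues are at least $\mu(R)$.

Let $\phi$ be an eigenfunction for the first positive Neumann eigenvalue $\lambda$. By Courant's theorem, the sets $\{\phi>0\}$ and $\{\phi<0\}$ are connected. If $\phi$ took both signs on each of the three sides, then there would be four boundary points, in cyclic order, at which its signs alternate. A path joining the two positive points would then meet a path joining the two negative points, which is impossible. Hence $\phi$ does not change sign on some side $e$.

Center $U_\lambda$ at the vertex opposite to $e$. Its normal derivative vanishes on the other two sides, so Green's formula gives
\[
\int_e\phi\,U_\lambda'(r)\,\partial_nr=0,
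\]
where $\partial_nr>0$. If $\lambda<\mu(R)$, then $U_\lambda'<0$ on $(0,R]$. In that case both $\phi$ and $\partial_n\phi$ vanish on $e$, which forces $\phi=0$.
\end{proof}

The hypotenuse of the $(2,p,q)$ triangle satisfies $\cosh R=\cot(\pi/p)\cot(\pi/q)$. For $(2,3,9)$ we denote it by $R_*$, so that $\cosh R_*=1.586\ldots$ and $R_*<1.036$. For $(2,3,7)$, $(2,3,8)$ and $(2,4,5)$ one has $R<0.87$. Lemma \ref{lem:triangle} and \eqref{eq:mu} give
\begin{equation}\label{eq:lower}
\lambda_*\geq\mu(R_*)>13.6
\qquad\text{and}\qquad
\lambda_1(2,3,7),\ \lambda_1(2,3,8),\ \lambda_1(2,4,5)>19.
\end{equation}

\subsubsection{Double covers}\label{sss:double}
Suppose that both ends of a side $e$ of $\mathcal T$ have even order, and let $p$ be the order of the opposite vertex. The triangle orbifold then has a double cover branched over the ends of $e$. Decompose functions on this cover by their parity under the reflections in the sides. The new eigenvalues of the cover are those of two mixed problems on $\mathcal T$:
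\begin{enumerate}
\item[(i)] Dirichlet on $e$ and Neumann on the other two sides;
\item[(ii)] Neumann on $e$ and Dirichlet on the other two sides.
\end{enumerate}
By reflection in the Neumann sides, these are Dirichlet eigenvalues of polygons made of $2p$ copies and of two copies of $\mathcal T$, respectively.

\subsection{Orbifolds of signature $(2,2,2,n)$}\label{ss:FN}
Fix $n\geq3$. We use the model
\[
\HH=\{(x,\theta):|\theta|<\pi/2\},\qquad ds^2=\sec^2\theta\,(dx^2+d\theta^2).
\]
The signed distance $r$ from the geodesic $\theta=0$ satisfies $\sinh r=\tan\theta$.

For $d>0$, let $\Omega_d$ be the quadrilateral with vertices $(0,0)$, $(d,0)$, $C=(d,\theta_C)$ and $P=(0,\theta_P)$, with angle $\pi/n$ at $P$ and three right angles. Let $w$ and $w'$ be the distances of $C$ and $P$ from the base. By \cite[Theorem 2.3.1]{Bu92},
\begin{equation}\label{eq:trig}
\tan\theta_C=\sinh w=\frac{\cos(\pi/n)}{\sinh d},\quad
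\tan\theta_P=\sinh w'=\frac{\cot(\pi/n)}{\tanh d},\quad
\cosh|PC|=\frac{\cosh d}{\sin(\pi/n)}.
\end{equation}
Along the side $PC$, the coordinate $\theta$ decreases from $\theta_P$ to $\theta_C$.

Double $\Omega_d$ along the three sides other than the base. The result is a disc $D_d$ with cone points $C$ and $P$ of orders $2$ and $n$, and with geodesic boundary parametrized by $x\in\mathbb{R}/2d\mathbb{Z}$. It contains the embedded \emph{collar} $0\leq\theta<\theta_C$, and its only non-trivial isometry is $x\mapsto-x$. Gluing the boundary to itself by $x\mapsto2\xi-x$ produces an orbifold $X(d,\xi)$ of signature $(2,2,2,n)$. Its two new cone points lie at $x=\xi$ and $x=\xi+d$. Up to isometry we may assume that $0\leq\xi\leq d/2$. The function $\lambda_1(X(d,\xi))$ is continuous in $(d,\xi)$.

By an \emph{arc} we mean a simple geodesic segment which joins two distinct cone points of order two and meets no other cone point. Cutting an orbifold of signature $(2,2,2,n)$ along an arc of length $d$ gives $D_d$. Hence each arc presents the orbifold as some $X(d,\xi)$; these are Fenchel--Nielsen coordinates.

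In $X(d,\xi)$, the segment from $C$ to the cone point $x=\xi+d$ is another arc. Its length $d'$ satisfies
\begin{equation}\label{eq:second}
\cosh d'=\cosh w\cosh\xi\leq\cosh w\cosh(d/2).
\end{equation}
In particular, the length $d$ of a shortest arc satisfies
\begin{equation}\label{eq:shortest}
\cosh d\leq\cosh w\cosh(d/2).
\end{equation}

\begin{lemma}\label{lem:collar}
Let $\eta$ be the proportion of the area of $X(d,\xi)$ which lies outside the collar. Then
\[
\lambda_1(X(d,\xi))\leq\frac1{1+2\eta}\Big(\frac{\pi^2}{\sinh^2w}+\frac{\pi^2}3-\frac12\Big).
\]
\end{lemma}

\begin{proof}
Put $t=\tan\theta$. The area element is $dx\,dt$, and the collar has area $A_0=2d\sinh w$. Let $f=\cos(\pi t/\sinh w)$ on the collar and $f=-1$ elsewhere. Since $|\nabla f|^2=(1+t^2)f_t^2$, the energy of $f$ is $A_0/2$ times the expression in parentheses. If $\bar f$ is the mean of $f$, then $\int(f-\bar f)^2=(1+2\eta)A_0/2$.
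\end{proof}

When $n=3$ we have
\begin{equation}\label{eq:eta}
1+2\eta=3-\frac{6d}{\pi\sinh d}.
\end{equation}
This increases with $d$. It exceeds $1.167$ at $d=0.5$ and exceeds $1.179$ at $d=0.54$.

\subsubsection{The half twist}
Let $n=3$ and put $Y_d=X(d,d/2)$. The isometry $x\mapsto-x$ of $D_d$ descends to $Y_d$. We call it the \emph{mirror} of $Y_d$. It reverses orientation and exchanges the two ends of the arc.

Let $X_*$ be obtained from the equilateral triangle with angles $2\pi/9$ by folding each side at its midpoint. It has signature $(2,2,2,3)$ and is a regular threefold cover of the $(2,3,9)$ orbifold. There is only one such cover, because the $(2,3,9)$ group has abelianization $\mathbb{Z}/3\mathbb{Z}$.

\begin{lemma}\label{lem:even}
Every eigenfunction for $\lambda_1(Y_d)$ is invariant under the mirror. Moreover, $\lambda_1(X_*)=\lambda_*$, and so $\lambda_*\leq16$.
\end{lemma}

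\begin{proof}
Let $\Omega$ be the union of $\Omega_d$ and its image under the half turn about $(d/2,0)$. It has area $\pi/3$. An eigenfunction on $Y_d$ which is odd under the mirror lifts to a Dirichlet eigenfunction of $\Omega$, so its eigenvalue exceeds $17$ by \eqref{eq:FK}. Since $\lambda_1(Y_d)\leq16$ by \eqref{eq:KMP3}, the first assertion follows.

Each reflection of the equilateral triangle preserves the arc joining two of the midpoints and exchanges its ends. It therefore acts on the corresponding disc $D_d$ as $x\mapsto-x$, with $\xi=d/2$. In other words, it is the mirror of a presentation $X_*=Y_d$. A first eigenfunction of $X_*$ is thus invariant under all three reflections, and it descends to the $(2,3,9)$ orbifold.
\end{proof}

\section{The first eigenvalue under twisting}\label{sec:twist}

Throughout this section $n=3$. Our goal is the following comparison.

\begin{proposition}\label{prop:twist}
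Let $0.54\leq d\leq0.85$ and $0\leq\xi<d/2$, and assume that $\lambda_1(X(d,\xi))\geq13.6$. Then
\[
\lambda_1(X(d,\xi))<\lambda_1(Y_d).
\]
\end{proposition}

\begin{remark}
We will turn an eigenfunction of $Y_d$ into a test function on $X(d,\xi)$. Its even Fourier modes along the arc have to be rotated, which costs energy. In exchange, the new gluing admits a correction in the first Fourier mode, which saves energy. The estimates for the cost and the saving have the same dependence on $\xi$, so a single inequality between Fourier coefficients handles all twists at once.
\end{remark}

\subsection{The Fourier expansion}
Let $\lambda=\lambda_1(Y_d)\leq16$, and let $\phi$ be a corresponding eigenfunction with $\max|\phi|=1$. Its lift to $\HH$ has period $2d$ in $x$, is even in $x$ by Lemma \ref{lem:even}, and is invariant under $(x,\theta)\mapsto(d-x,-\theta)$. With $\nu=\pi/d$, we therefore have on all of $\HH$ that
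\[
\phi(x,\theta)=\sum_{k\geq0}c_k(\theta)\cos(k\nu x),\qquad c_k(-\theta)=(-1)^kc_k(\theta),
\]
where
\[
c_k''=V_kc_k,\qquad V_k(\theta)=k^2\nu^2-\lambda\sec^2\theta.
\]
Set $a_k=c_k(0)$, which vanishes for odd $k$, and set $b=c_1'(0)$. In our range of $d$, formula \eqref{eq:trig} gives
\begin{equation}\label{eq:range}
2\nu>7.39,\qquad\theta_C>0.48,\qquad0.5016<w<0.8,\qquad
\lambda\sec^2\theta_C\leq16+\frac4{d^2}<1.6\,\nu^2.
\end{equation}

\subsection{Two test functions}
The space $H^1(X(d,\xi))$ consists of those $f\in H^1(D_d)$ whose boundary values are even about $x=\xi$. Consider the quadratic form
\[
\cQ(f)=\int_{D_d}\big(|\nabla f|^2-\lambda f^2\big).
\]
We have $\cQ(\phi)=0$. For $\psi\in H^1(D_d)$, Green's formula gives
\begin{equation}\label{eq:Green}
\cQ(\phi+\psi)=\cQ(\psi)-2\int_0^{2d}\phi_\theta(x,0)\,\psi(x,0)\,dx.
\end{equation}
Note that $\phi_\theta(x,0)$ contains only odd Fourier modes.

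For $\gamma>0$, let $\chi_\gamma(\theta)=\sinh(\gamma(\theta_C-\theta))/\sinh(\gamma\theta_C)$ on the collar, extended by zero to $D_d$. For $k\geq1$, the function $\chi_\gamma(\theta)\cos(k\nu x+\alpha)$ has mean zero, and functions of this type with different $k$ are $\cQ$-orthogonal. If $V_k\leq\gamma^2$, then
\begin{equation}\label{eq:cost}
\cQ\big(\chi_\gamma\cos(k\nu x+\alpha)\big)
=d\int_0^{\theta_C}\big(\chi_\gamma'^2+V_k\chi_\gamma^2\big)\,d\theta
\leq d\,\gamma\coth(\gamma\theta_C).
\end{equation}
For $k\geq2$ we take $\gamma=k\nu$, and then the right side is at most $1.01\,dk\nu$ by \eqref{eq:range}.

\begin{lemma}\label{lem:twelve}
We have $\lambda_1(X(d,\xi))\leq\lambda+1.6$. Under the hypotheses of Proposition \ref{prop:twist}, it follows that $\lambda\geq12$.
\end{lemma}

\begin{proof}
The function $f=\phi-\sum_{k\geq2}a_k\chi_{k\nu}\cos(k\nu x)$ is non-zero, has mean zero, and is constant on $\partial D_d$. Hence it is a test function on $X(d,\xi)$. By \eqref{eq:Green} and \eqref{eq:cost},
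\[
\cQ(f)\leq1.01\,d\sum_{k\geq2}k\nu\,a_k^2.
\]
Let $k\geq2$ be even and put $\kappa=0.77\,k\nu$. On the collar we have $V_k\geq\kappa^2$ by \eqref{eq:range}, and $\chi_{k\nu}\leq e^{-\kappa\theta}$. Therefore
\[
|c_k-a_k\chi_{k\nu}|\geq|a_k|\big(\cosh\kappa\theta-e^{-\kappa\theta}\big)=|a_k|\sinh\kappa\theta.
\]
The quantity $K^{-1}\int_0^{0.48}\sinh^2(0.77K\theta)\,d\theta$ increases with $K$ and exceeds $0.66$ at $K=7.39$. Thus $\int f^2\geq0.66\,d\sum_{k\geq2}k\nu\,a_k^2$, and so $\cQ(f)\leq1.6\int f^2$.
\end{proof}

From now on we assume that $12\leq\lambda\leq16$. We fix a number $\gamma$ with
\begin{equation}\label{eq:gamma}
\gamma^2\geq\max(\nu^2-12,\ 8),
\end{equation}
and we put
\[
\Lambda=\gamma\coth(\gamma\theta_C),\qquad L=1.01\,\nu\sum_{k\geq2}k^3a_k^2.
\]

\begin{lemma}\label{lem:criterion}
If $b^2>\Lambda L$, then $\lambda_1(X(d,\xi))<\lambda$ for all $0\leq\xi<d/2$.
\end{lemma}

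\begin{proof}
Write $\nu\xi=\pi/2-\alpha$ with $0<\alpha\leq\pi/2$. For real $s$, let
\[
\psi=s\chi_\gamma\sin(\nu x+\alpha)
+\sum_{k\geq2}a_k\chi_{k\nu}\big(\cos(k\nu x+k\alpha)-\cos(k\nu x)\big).
\]
Only even $k$ contribute to the sum. Hence the boundary values of $\phi+\psi$ are even about $x=\xi$, and $\phi+\psi$ is a function of mean zero on $X(d,\xi)$.

For even $k$, the difference of cosines has amplitude $2|\sin(k\alpha/2)|\leq k\sin\alpha$. Also, $V_1\leq\gamma^2$. By \eqref{eq:Green} and \eqref{eq:cost},
\[
\cQ(\phi+\psi)\leq d\big(\Lambda s^2-2sb\sin\alpha+L\sin^2\alpha\big).
\]
For $s=b\sin\alpha/\Lambda$, the right side equals $d\sin^2\alpha\,(L-b^2/\Lambda)$, which is negative.
\end{proof}

\subsection{Estimates for the Fourier modes}
The higher modes are bounded on the whole of $\HH$ and grow rapidly as one leaves the axis, so they must be small on $\Omega_d$. To quantify this, for $0\leq\sigma\leq1$ we set
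\begin{align*}
I(d,\sigma)&=\nu\Big(\arctan\frac\nu2-\arctan\frac{\sigma\nu}2\Big)=\int_\sigma^1\frac{2\,dy}{y^2+(2d/\pi)^2},\\
\varepsilon_k(d,\sigma)&=\exp\Big(-kI(d,\sigma)+\frac{5(1-\sigma)}k\Big).
\end{align*}
The points $C$ and $P$ correspond to the values
\[
\sigma_C=\frac{2\tan\theta_C}\nu=\frac d{\pi\sinh d},\qquad
\sigma_P=\frac{2\tan\theta_P}\nu=\frac{2d}{\pi\sqrt3\tanh d}<1.
\]

\begin{lemma}\label{lem:high}
Let $k\geq2$. Then $\varepsilon_k(d,\sigma)$ is increasing in $d$ and in $\sigma$, and
\[
|a_k|\leq\frac8\pi\,\varepsilon_k(d,0),\qquad
\max_{[0,\theta_P]}|c_k|\leq1.3\,\varepsilon_k(d,\sigma_P),\qquad
|c_k'(\theta_C)|\leq1.3\,k\nu\,\varepsilon_k(d,\sigma_C).
\]
\end{lemma}

\begin{proof}
Put $K=k\nu>7.39$, $\beta=10/K<1.36$ and $\Theta=\arctan(\nu/2)$. Define
\[
G(\theta)=K\theta-\beta\tan\theta,\qquad g=\cosh G.
\]
On $[0,\Theta]$ we have $\beta\sec^2\theta\leq\beta+5K/8<K$, so $G$ is increasing there. If $\tan\theta=\sigma\nu/2$, then $\varepsilon_k(d,\sigma)=e^{G(\theta)-G(\Theta)}$. This proves monotonicity in $\sigma$. Monotonicity in $d$ is clear from the integral formula for $I$.

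Put $s=\beta\tan\theta$, so that $0\leq s\leq5/2$ on $[0,\Theta]$. Differentiation gives
\[
\frac{g''}g=K^2-\big(20-\beta^2-s^2+2s\tanh G\big)\sec^2\theta.
\]
If $\tan\theta\leq1$, the bracket is at least $20-2\beta^2>16$. If $\tan\theta\geq1$, then $G>4$, so $s^2-2s\tanh G\leq1.3$ and the bracket again exceeds $16$. Hence $g''\leq V_kg$ on $[0,\Theta]$.

We may assume that $c_k$ is positive for small $\theta>0$. The Wronskian $c_k'g-c_kg'$ is non-negative at $0$ and is non-decreasing as long as $c_k\geq0$. Therefore $c_k/g$ and $c_k$ are non-decreasing on $[0,\Theta]$. Since $|\phi|\leq1$, we have $c_k(\Theta)\leq4/\pi$, and so
\begin{equation}\label{eq:ck}
0\leq c_k(\theta)\leq\frac4\pi\,\frac{\cosh G(\theta)}{\cosh G(\Theta)}
\leq\frac4\pi\big(1+e^{-2G(\theta)}\big)e^{G(\theta)-G(\Theta)}.
\end{equation}
Taking $\theta=0$ gives the first estimate. For $\theta_C\leq\theta\leq\Theta$ we have $G(\theta)\geq G(0.48)>2.8$, so the factor in front of the last exponential in \eqref{eq:ck} is less than $1.28$. This gives the second estimate.

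Finally, $V_k\leq K^2$, so comparison with $\sinh K\theta$ yields
\[
0\leq c_k'(\theta_C)\leq K\coth(K\theta_C)\,c_k(\theta_C)\leq1.01\,Kc_k(\theta_C).
\]
The third estimate follows.
\end{proof}

For the two lowest modes we set
\[
m=3.6\sin\big(\min(2.95,\ 4.07\,w)\big),\qquad
M=\frac{\sinh(\gamma\theta_P)}\gamma,\qquad
M'=\cosh(\gamma\theta_C).
\]

\begin{lemma}\label{lem:low}
We have
\[
\max_{[0,\theta_P]}|c_0|\leq|a_0|,\qquad|c_0'(\theta_C)|\geq m|a_0|,\qquad
\max_{[0,\theta_P]}|c_1|\leq M|b|,\qquad|c_1'(\theta_C)|\leq M'|b|.
\]
\end{lemma}

\begin{proof}
The potentials $V_k$ decrease for $\theta\geq0$. Wherever $V_k<0$, we therefore have
\begin{equation}\label{eq:Sonin}
\big(c_k^2-c_k'^2/V_k\big)'=c_k'^2\,V_k'/V_k^2\leq0.
\end{equation}
For $k=0$ this gives the first estimate.

For $k=1$ we may assume that $b>0$. Up to its first critical point, $c_1$ lies between $0$ and $b\sinh(\gamma\theta)/\gamma$, because $V_1\leq\gamma^2$. From that point on $V_1<0$, and \eqref{eq:Sonin} shows that $|c_1|$ never exceeds the first critical value. This proves the third estimate. On the collar, \eqref{eq:range} gives $V_1\geq(\pi^2-4)/d^2-16>-8$. Thus $|V_1|\leq\gamma^2$ there, and the fourth estimate follows by comparison with $y''=\gamma^2y$.

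It remains to bound $c_0'(\theta_C)$ from below. In terms of the distance $r$, the function $z=\sqrt{\cosh r}\,dc_0/dr$ satisfies
\[
\frac{d^2z}{dr^2}+\Big(\omega^2-\frac34\tanh^2r\Big)z=0,\qquad z(0)=0,\qquad\frac{dz}{dr}(0)=-\lambda a_0,
\]
where $\omega=\sqrt{\lambda+1/2}$ lies between $3.5$ and $4.07$. Lemma \ref{lem:collar}, together with \eqref{eq:sinh}, \eqref{eq:eta} and $w<0.8$, gives
\[
\lambda\leq\frac1{1.179}\Big(\frac{\pi^2}{w^2}+\frac{\pi^2w^2}{15}-\frac12\Big)\leq\frac{\pi^2}{1.179\,w^2}.
\]
Hence $\omega^2w^2\leq\pi^2/1.179+0.32<2.95^2$. We conclude that
\[
\pi/2<\omega w\leq\min(2.95,\ 4.07\,w).
\]
Sturm comparison now gives $|z(w)|\geq\lambda|a_0|\sin(\omega w)/\omega$. Since $dr/d\theta=\cosh r$, we get
\[
|c_0'(\theta_C)|=\sqrt{\cosh w}\,|z(w)|\geq1.062\cdot\frac{12}{\sqrt{12.5}}\,\sin(\omega w)\,|a_0|\geq m|a_0|.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:twist}}
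By Lemmas \ref{lem:twelve} and \ref{lem:criterion}, it suffices to show that $|b|>\sqrt{\Lambda L}$. Put
\[
E=1.3\sum_{k\geq2}\varepsilon_k(d,\sigma_P),\qquad
E'=1.3\,\nu\sum_{k\geq2}k\,\varepsilon_k(d,\sigma_C).
\]
The maximum of $|\phi|$ is attained on $\Omega_d$, where $0\leq\theta\leq\theta_P$. By Lemmas \ref{lem:high} and \ref{lem:low},
\[
1\leq|a_0|+M|b|+E.
\]
The point $C$ is fixed by a half turn which preserves $\phi$, so the gradient of $\phi$ vanishes there. Thus $\sum_k(-1)^kc_k'(\theta_C)=0$, and the same lemmas give
\[
m|a_0|\leq M'|b|+E'.
\]
Eliminating $a_0$, we obtain
\begin{equation}\label{eq:b}
|b|\geq\frac{1-E-E'/m}{M+M'/m}.
\end{equation}
On the other hand, Lemma \ref{lem:high} gives
\begin{equation}\label{eq:L}
L\leq1.01\,\nu\,\frac{64}{\pi^2}\sum_{k\geq2,\ k\text{ even}}k^3\varepsilon_k(d,0)^2.
\end{equation}

We evaluate these bounds on four intervals $[d_-,d_+]$. The quantities $\nu$, $w$, $\theta_C$, $\theta_P$ and $\sigma_C$ decrease with $d$, while $\sigma_P$ increases. Each is therefore bounded by its value at an endpoint. Let $\bar\sigma_P$ and $\bar\sigma_C$ be the resulting upper bounds for $\sigma_P$ and $\sigma_C$. By Lemma \ref{lem:high}, we may evaluate the $\varepsilon_k$ at $d_+$ and at $\sigma=\bar\sigma_P$, $\bar\sigma_C$ or $0$. In the three series, the terms after $k=3$ are bounded by means of $\varepsilon_{k+1}\leq e^{-I}\varepsilon_k$.

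The results are listed below, with every entry rounded in the direction shown. The chosen values of $\gamma$ satisfy \eqref{eq:gamma}.
\[
\renewcommand{\arraystretch}{1.12}
\begin{array}{r|cccc}
[d_-,d_+]&[0.54,0.62]&[0.62,0.72]&[0.72,0.80]&[0.80,0.85]\\ \hline
\gamma=&4.7&3.7&2.9&2.9\\
\nu\leq&5.818&5.068&4.364&3.927\\
w\leq&0.796&0.699&0.602&0.537\\
\theta_C\geq&0.647&0.567&0.512&0.481\\
\theta_C\leq&0.724&0.648&0.568&0.513\\
\theta_P\leq&0.865&0.809&0.753&0.716\\
\bar\sigma_P=&0.414&0.429&0.443&0.453\\
\bar\sigma_C=&0.304&0.299&0.293&0.287\\
I(d_+,\bar\sigma_P)\geq&1.953&1.695&1.507&1.396\\
I(d_+,\bar\sigma_C)\geq&2.728&2.456&2.268&2.169\\
I(d_+,0)\geq&6.054&4.978&4.318&3.972\\ \hline
E\leq&0.13&0.21&0.31&0.38\\
E'\leq&0.40&0.61&0.79&0.89\\
m\geq&0.68&1.05&2.29&2.94\\
M\leq&6.3&2.7&1.52&1.36\\
M'\leq&15.1&5.6&2.7&2.33\\
\Lambda\leq&4.8&3.9&3.3&3.3\\
\text{by \eqref{eq:L}},\ L\leq&1.4\cdot10^{-6}&9\cdot10^{-5}&1.1\cdot10^{-3}&3.9\cdot10^{-3}\\ \hline
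\text{by \eqref{eq:b}},\ |b|\geq&0.009&0.026&0.127&0.147\\
\sqrt{\Lambda L}\leq&0.003&0.019&0.061&0.114
\end{array}
\]
In every column $|b|>\sqrt{\Lambda L}$, which proves the proposition.\qed

\section{The maximum of $\lambda_1$ in signature $(2,2,2,3)$}\label{sec:max}

We now use Proposition \ref{prop:twist} to show that a maximizer has a symmetry of order three.

\begin{theorem}\label{thm:max}
Every orbifold $X$ of signature $(2,2,2,3)$ satisfies $\lambda_1(X)\leq\lambda_1(2,3,9)$. Equality holds if and only if $X$ is isometric to $X_*$.
\end{theorem}

\begin{proof}
Present $X$ as $X(d,\xi)$ by means of a shortest arc, and put $c=\cosh d$. By \eqref{eq:trig},
\begin{equation}\label{eq:h}
\cosh^2w\,\cosh^2(d/2)=\frac{c+1}2+\frac1{8(c-1)}.
\end{equation}
Then \eqref{eq:shortest} reads $8c^3-12c^2+3\leq0$. This implies $c<1.27$, so $d<0.72$.

Short arcs are handled by Lemma \ref{lem:collar} and \eqref{eq:eta}. If $d\leq0.5$, then
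\[
\lambda_1(X)\leq4\pi^2\sinh^2(0.5)+2.79<13.6.
\]
If $0.5\leq d\leq0.54$, then
\[
\lambda_1(X)\leq\big(4\pi^2\sinh^2(0.54)+2.79\big)/1.167<13.6.
\]
On the other hand, $\lambda_1(X_*)=\lambda_*>13.6$ by Lemma \ref{lem:even} and \eqref{eq:lower}. The set of parameters $0.54\leq d\leq0.72$, $0\leq\xi\leq d/2$ is compact, so $\lambda_1$ attains its maximum over all orbifolds of signature $(2,2,2,3)$. It remains to show that every maximizer $X$ is isometric to $X_*$.

Let $A$ and $B$ be the ends of a shortest arc of $X$. By Proposition \ref{prop:twist}, the twist along this arc is $\xi=d/2$. So $X$ has a mirror which exchanges $A$ and $B$.

Next consider the arc from $C$ to $B$ described in \eqref{eq:second}, of length $d'\geq d$. Now $\cosh^2d'$ equals the right side of \eqref{eq:h}, which decreases for $1<c\leq3/2$. Its value at $d=0.54$ is $1.911\ldots$, whereas $\cosh^2(0.85)=1.914\ldots$. Hence $0.54\leq d'<0.85$, and Proposition \ref{prop:twist} applies to this arc as well. So $X$ also has a mirror which exchanges $B$ and $C$.

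The product of the two mirrors is a conformal automorphism of the underlying sphere. It fixes $P$ and permutes $A,B,C$ cyclically. Its cube fixes four points, so it has order three, and its fixed points are $P$ and one regular point. The quotient of $X$ by this isometry therefore has signature $(2,3,9)$, and $X=X_*$.
\end{proof}

\begin{corollary}\label{cor:246}
We have $\lambda_1(3,4,4)\leq\lambda_1(2,4,6)<\lambda_*$.
\end{corollary}

\begin{proof}
The first inequality holds because the $(3,4,4)$ orbifold is a double cover of the $(2,4,6)$ orbifold.

Let $X$ be the double cover of the $(2,4,6)$ orbifold branched over the points of orders $4$ and $6$. It has signature $(2,2,2,3)$. By Section \ref{sss:double}, its new eigenvalues are Dirichlet eigenvalues of polygons of area at most $4\cdot\pi/12$, so they exceed $17$. Since $\lambda_1(X)\leq16$, we get $\lambda_1(X)=\lambda_1(2,4,6)$.

The orientation preserving isometries of an orbifold of signature $(2,2,2,3)$ fix the point of order three, so they form a cyclic group. This group acts faithfully on the other three cone points, so it cannot have elements of both orders two and three. Hence $X$ is not isometric to $X_*$, and Theorem \ref{thm:max} gives the strict inequality.
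\end{proof}

\section{Determining the bass note spectrum}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a closed, connected, orientable hyperbolic $2$-orbifold.
\begin{enumerate}
\item[(i)] We have $\lambda_1(X)>\lambda_1(2,3,9)$ if and only if $X$ has signature $(2,3,7)$, $(2,4,5)$, $(2,3,8)$ or $(3,3,4)$. Furthermore, $\lambda_1(3,3,4)=\lambda_1(2,3,8)$.
\item[(ii)] We have $\lambda_1(X)=\lambda_1(2,3,9)$ if and only if $X$ is the $(2,3,9)$ orbifold or $X_*$.
\item[(iii)] Every number in $(0,\lambda_1(2,3,9)]$ is the first eigenvalue of some orbifold.
\end{enumerate}
Consequently, the conjectured equality \eqref{eq:conj} holds.
\end{theorem}

\subsection{The signatures $(2,5,5)$ and $(2,2,2,4)$}
These two signatures escape the general bounds, so we treat them first.

\begin{lemma}\label{lem:pentagon}
We have $\lambda_1(2,5,5)<13.6$.
\end{lemma}

\begin{proof}
The $(2,5,5)$ orbifold is the double cover of the $(2,4,5)$ orbifold branched over the points of orders $2$ and $4$. Let $\Pi$ be the regular right-angled pentagon. Its Dirichlet ground state is invariant under all its symmetries, so Section \ref{sss:double} gives $\lambda_1(2,5,5)\leq\lambda^D(\Pi)$.

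Center $\Pi$ at the origin of the Poincar\'e disc. Its inradius $r_0$ satisfies $\cosh r_0=\cos(\pi/4)/\sin(\pi/5)$. The tangent lines at the midpoints of its sides bound a Euclidean regular pentagon contained in $\Pi$, whose Euclidean inradius $a=\tanh(r_0/2)$ satisfies $a^2>0.09214$. The Schwarz--Christoffel map from the unit disc onto this pentagon is
\[
F(\zeta)=\varrho\int_0^\zeta(1+z^5)^{-2/5}\,dz,
\qquad\text{where}\qquad
\frac a\varrho=\frac15B\Big(\frac15,\frac35\Big)\cos\frac\pi5=0.9501\ldots
\]
and $B$ is the beta function. Thus $\varrho^2>0.102$.

We transplant $J_0(j_0|\zeta|)$ by $F$ and extend it by zero. Its energy is $j_0^2$ times its squared Euclidean $L^2$ norm on the unit disc. The pulled back area density is
\[
\frac{4|F'|^2}{(1-|F|^2)^2}\geq4|F'|^2+8|FF'|^2.
\]
By Parseval's formula, the mean of the right side over $|\zeta|=t$ is at least $4\varrho^2(1+2\varrho^2t^2)$. We also have the classical identity
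\[
\frac{\int_0^1t^3J_0(j_0t)^2\,dt}{\int_0^1tJ_0(j_0t)^2\,dt}=\frac13\Big(1-\frac2{j_0^2}\Big)>0.218.
\]
Therefore
\[
\lambda^D(\Pi)\leq\frac{j_0^2}{4\varrho^2(1+0.436\,\varrho^2)}<13.6.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:2224}
Every orbifold $X$ of signature $(2,2,2,4)$ satisfies $\lambda_1(X)<\lambda_*$.
\end{lemma}

\begin{proof}
Take $n=4$ in Section \ref{ss:FN}, and let $d$ be the length of a shortest arc. If $d\geq1$, then $\cosh w<1.17$ and $\cosh d/\cosh(d/2)>1.36$, contrary to \eqref{eq:shortest}. If $d\leq0.6$, then Lemma \ref{lem:collar} gives $\lambda_1(X)\leq2\pi^2\sinh^2(0.6)+2.79<11$.

If $0.6\leq d\leq1$, then \eqref{eq:trig} shows that $\cosh w'$ and $\cosh|PC|$ both exceed $1.6>\cosh R_*$. The sector at $P$ of radius $\min(w',|PC|)$ lies in $\Omega_d$. By Lemma \ref{lem:disc} and \eqref{eq:lower}, we get $\lambda_1(X)<\mu(R_*)\leq\lambda_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
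Recall that $13.6<\lambda_*\leq16$. If $X$ has positive genus, then $\lambda_1(X)<9$ by \eqref{eq:KMP3}.

Suppose that $X$ has genus zero and at least four cone points. The signatures $(2,2,2,3)$ and $(2,2,2,4)$ are covered by Theorem \ref{thm:max} and Lemma \ref{lem:2224}. In all other cases $\area(X)\geq3\pi/5$, and \eqref{eq:Hersch} gives $\lambda_1(X)\leq40/3<13.6$.

Now let $X$ have signature $(p_1,p_2,p_3)$ with $p_1\leq p_2\leq p_3$, and put $\alpha_i=\pi/p_i$. The altitude $H$ from the vertex of order $p_3$ satisfies
\[
\cosh^2H=\frac{\cos^2\alpha_1+\cos^2\alpha_2+2\cos\alpha_1\cos\alpha_2\cos\alpha_3}{\sin^2\alpha_3},
\]
which increases with each $p_i$. One finds that $\cosh H>1.6$ for
\[
(2,3,10),\quad(2,4,7),\quad(2,5,6),\quad(3,3,5),\quad(4,4,4).
\]
For every triple which is termwise at least one of these, Lemma \ref{lem:disc} gives $\lambda_1(X)\leq\mu(H)<\mu(R_*)\leq\lambda_*$. The remaining hyperbolic triples are
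\[
(2,3,7),\ (2,3,8),\ (2,4,5),\ (3,3,4),\ (2,3,9),\ (2,4,6),\ (3,4,4),\ (2,5,5).
\]
The first three have $\lambda_1>19$ by \eqref{eq:lower}. The last three have $\lambda_1<\lambda_*$ by Corollary \ref{cor:246} and Lemma \ref{lem:pentagon}.

The $(3,3,4)$ orbifold is the double cover of the $(2,3,8)$ orbifold branched over the points of orders $2$ and $8$. By Section \ref{sss:double}, its new eigenvalues are Dirichlet eigenvalues of polygons of area at most $6\cdot\pi/24$. They exceed $23.5$ by \eqref{eq:FK}, while $\lambda_1(3,3,4)<23.4$ by \eqref{eq:KMP3}. Hence $\lambda_1(3,3,4)=\lambda_1(2,3,8)$. This proves (i) and (ii).

For (iii), the continuous function $d\mapsto\lambda_1(Y_d)$ takes the value $\lambda_*$. By Lemma \ref{lem:collar}, it is less than $3$ for small $d$. So $[3,\lambda_*]\subset\cB$. On the connected moduli space of closed surfaces of genus two, $\lambda_1$ is continuous and tends to zero when a separating geodesic is pinched \cite[Chapter 8]{Bu92}. It exceeds $3.8$ at the Bolza surface, by a theorem of Jenni \cite{Je84}. So $(0,3]\subset\cB$ as well.\qed

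\end{document}
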